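\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\F}{\mathcal{F}}

\title{\bf How Nasty Can Nice Point Sets Get?\\
An Upper Bound Theorem for Bounded Spread}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study convex hulls and Delaunay triangulations of $n$ points with
spread $\Delta$ in any fixed dimension $d$. For points in general
position with $b$-bit coordinates, we prove that the convex hull has
complexity at most
\[
  b^{O(1)}\prod_{i=1}^{\floor{d/2}}\min\{n,\Delta^{d+1-2i}\}
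  \;\le\; b^{O(1)}\Delta^{\floor{d^2/4}}.
\]
The product is attained, up to a constant factor, for all $n$ and
$\Delta$ with $b=O(\log\Delta)$. The same results hold for weighted
Delaunay triangulations in $\R^{d-1}$. For ordinary Delaunay
triangulations in $\R^d$ and $b=O(\log\Delta)$, the worst-case
complexity is $\Delta^{d^2/4+O(1)}$, where the constant in the exponent
does not depend on $d$. When $\Delta\ge\sqrt n$, we determine it up to
logarithmic factors in every dimension.
\end{abstract}

\section{Introduction}

By McMullen's Upper Bound Theorem \cite{mcmullen}, the convex hull of
$n$ points in $\R^d$ has $O(n^{\floor{d/2}})$ faces, and their Delaunay
triangulation has $O(n^{\ceil{d/2}})$. The standard examples attaining
these bounds place all the points on curves. Much smaller bounds are
known for random points \cite{dwyer}, for even samples of polyhedra
\cite{ab,aad}, and for even samples of generic surfaces in $\R^3$
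\cite{abl}. Each of these results assumes a good deal about where the
points come from.

Erickson \cite{nice} proposed assuming only a bound on the
\emph{spread} $\Delta$, the diameter of the set divided by its smallest
distance. In $\R^3$ he constructed Delaunay triangulations of
complexity $\Omega(\min\{\Delta^3,n\Delta,n^2\})$ and proved an upper
bound of $O(\Delta^4)$, which he later improved to $O(\Delta^3)$
\cite{dense}. He made two conjectures about higher dimensions: that the
complexity is $O(\Delta^d)$, and that complexity $\Omega(n^{\ceil{d/2}})$
forces $\Delta=\Omega(n)$. We know of no published upper bound on the
total complexity in high dimensions whose exponent has a smaller
leading term than $d^2/2$. That term comes from substituting
$n=O(\Delta^d)$ into the Upper Bound Theorem.

We show that for inputs of moderate precision, the correct leading term
is $d^2/4$. Let
\[
  U_d(n,\Delta)=\prod_{i=1}^{\floor{d/2}}\min\{n,\Delta^{d+1-2i}\}.
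\]
This function equals $n^{\floor{d/2}}$ when $\Delta\ge n$ and
$\Delta^{\floor{d^2/4}}$ when $n\ge\Delta^{d-1}$. In
Section~\ref{S:spread}, we prove that the worst-case complexity of a
convex hull in $\R^d$ is $U_d(n,\Delta)$, up to a factor polynomial in
the number of bits per coordinate. For weighted Delaunay
triangulations, or equivalently power diagrams, the answer is
$U_{d+1}(n,\Delta)$.

The latter bound is also tight for unweighted Delaunay triangulations
whenever $\Delta\ge\sqrt n$. At $\Delta=\sqrt n$ it equals $n^{d/2}$,
which extends Erickson's $n^{3/2}$ to every dimension. His second
conjecture therefore holds in odd dimensions, up to the precision
factor, and fails in even dimensions $d\ge4$. The first conjecture
fails for every $d\ge 4$.

In Section~\ref{S:curved}, we exploit the curvature of the lifting
paraboloid. We show that for $O(\log\Delta)$-bit coordinates, and in
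particular for $O(\log n)$-bit coordinates, the Delaunay triangulation
has complexity $O(\Delta^{\floor{d^2/4}+38})$. Our lower bound is
$\Omega(\Delta^{\floor{d^2/4}+1})$.

Both upper bounds rest on one reduction. Given many faces with $j$
vertices, we find a projection that removes one vertex from many of the
faces and \emph{two} dimensions from the space, while increasing the
spread by only a constant factor. We find it using the Hilbert metric,
whose balls are essentially the Macbeath regions of cap covering theory
\cite{elr,bl,vw,am}.

Throughout the paper, hidden constants may depend on the dimension,
except where we say otherwise, and $n$ and $\Delta$ exceed a suitable
constant. The complexity of a complex is its total number of faces. A
point set has \emph{precision} $b\ge2$ if its coordinates, and its
weights if any, are integers of absolute value at most $2^b$. The
integer grid may be far finer than the smallest distance in the set. We
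regard a weighted Delaunay triangulation as the lower hull of lifted
points $(y,w)$, and we call the height $w$ the weight. The unweighted
case is $w=|y|^2$. \emph{General position} means that no $D+1$ of the
points, lifted where appropriate, lie on a hyperplane of their ambient
space $\R^D$.

\section{Spread in Every Dimension}
\label{S:spread}

\subsection{Lower Bounds}

Our construction adds two dimensions at a time. One step joins a new
family of points to all the old faces, in the spirit of inductive
constructions of neighborly polytopes \cite{gp}. The other stacks thin
copies of the result, much as Erickson packs copies of his helix
\cite{nice}.

All weighted points $(y,w)$ in this subsection have coordinates bounded
by $\Delta^{O(1)}$. We call $y$ the \emph{base point}. A subset
$\sigma$ of a weighted set is \emph{stable} if
\begin{itemize}
\item its base points span a simplex of $(|\sigma|-1)$-dimensional
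volume at least $\Delta^{-O(1)}$, and
\item some function $w-\ell(y)$, where $\ell$ is affine with
coefficients bounded by $\Delta^{O(1)}$, vanishes on $\sigma$ and is at
least $\Delta^{-O(1)}$ at every other point.
\end{itemize}
Stable sets are faces of the lower hull. They remain stable if every
coordinate is perturbed by a sufficiently small power of $\Delta$,
because the first condition lets us cancel the errors on $\sigma$ by a
small change in $\ell$. Thus we can round the points to a grid of mesh
$\Delta^{-O(1)}$. By rounding them one at a time to a fine enough grid,
we can also put them in general position.

Let $X_m$ denote either the unit ball in $\R^m$ for every $m$, or the
unit sphere in $\R^m$ for every $m$. An \emph{$m$-pattern} is a
weighted set whose base points lie in $X_m$ and are $\Omega(1/\Delta)$
apart. An \emph{$m$-layer} is a weighted set with base points
$(y,a)\in X_m\times\R$ whose components $y$ are $\Omega(1/\Delta)$
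apart.

\begin{lemma}\label{L:cone}
Suppose there is an $m$-pattern with $n'$ points and $F$ stable sets.
For any positive integer $N\le\Delta^{\dim X_{m+1}}$, there is an
$(m+1)$-layer with $n'+N$ points and at least $NF$ stable sets.
\end{lemma}

\begin{proof}
We use coordinates $(y,s,a,w)$, where $(y,s)\in X_{m+1}$. Move each old
point $(y,w)$ to $(y,0,0,\e w)$. Choose $N$ points $(y_t,s_t)\in
X_{m+1}$ that are $\Omega(1/\Delta)$ apart and have $s_t\ge1/2$, and
add the points $(y_t,\,s_t,\,s_tt,\,s_tt^2)$ for $1\le t\le N$.

Let $\sigma$ be an old stable set with function $w-\ell(y)$, fix an
index $r$, and consider
\[
  w-\e\ell(y)-2ra+s\bigl(r^2+\e\ell(y_r)/s_r\bigr).
\]
On the old points, this is $\e$ times the old function. At the $t$th
new point, its value is
\[
  s_t(t-r)^2-\e\bigl(\ell(y_t)-s_t\ell(y_r)/s_r\bigr).
\]
This is zero if $t=r$, and at least $1/4$ otherwise if $\e$ is a small
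enough power of $\Delta$. The $r$th new base point is at distance at
least $1/2$ from the hyperplane $s=0$. So adding that point to $\sigma$
gives a stable set.
\end{proof}

\begin{lemma}\label{L:stack}
Suppose there is an $m$-layer with $n'$ points and $F$ stable sets. For
any positive integer $c\le\Delta$, there is an $(m+1)$-pattern with
$cn'$ points and at least $cF$ stable sets.
\end{lemma}

\begin{proof}
For $1\le i\le c$, let $z_i=i/(2\Delta)$. The $i$th copy of the point
$(y,a,w)$ has base point
\[
  (Y,z)=\bigl(\sqrt{1-z^2}\,y,\;z\bigr),\qquad z=z_i+\beta a,
\]
and weight $W=w+M(2z_iz-z_i^2)$. In the coordinates $Y/\sqrt{1-z_i^2}$,
$(z-z_i)/\beta$, and $w$, the $i$th copy differs from the layer by at
most $\beta\Delta^{O(1)}$. Let $\beta$ be a small enough power of
$\Delta$. Then each stable set of the layer is stable within the $i$th
copy, with a function
\[
  W-M(2z_iz-z_i^2)-\ell(Y,z),
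\]
where $\ell$ does not depend on $M$. On any other copy $j$, this
function equals
\[
  w-\ell(Y,z)+M\bigl((z-z_i)^2-(z-z_j)^2\bigr),
\]
which exceeds $1$ if $M$ is a large enough power of $\Delta$. The base
points lie in $X_{m+1}$ and are $\Omega(1/\Delta)$ apart.
\end{proof}

Write $n_m=\min\{n,\Delta^{\dim X_m}\}$. We apply these lemmas in turn
with $N=\floor{n_{m+1}}$ and $c=\floor{n_{m+2}/n_{m+1}}$. This turns an
$m$-pattern with $O(n_m)$ points into an $(m+2)$-pattern with
$O(n_{m+2})$ points, and multiplies the number of stable sets by
$\Omega(n_{m+2})$. Constant factors in the size and the spread can be
removed by first dividing $n$ and $\Delta$ by constants.

\begin{theorem}\label{T:lowhull}
For any $d\ge2$, $n$, and $\Delta$, there is a set of at most $n$
points in general position in $\R^d$, with spread at most $\Delta$ and
precision $O(\log\Delta)$, whose convex hull has complexity
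$\Omega(U_d(n,\Delta))$. The same holds for weighted Delaunay
triangulations in $\R^{d-1}$.
\end{theorem}

\begin{proof}
Let each $X_m$ be a ball. A single point is a $0$-pattern with one
stable set. Evenly spaced points with $w=y^2$ form a $1$-pattern with
$\floor{n_1}$ stable sets. By induction, there is a $(d-1)$-pattern
with $\Omega(n_{d-1}n_{d-3}\cdots)=\Omega(U_d(n,\Delta))$ stable sets.
Scale its weights into $[-1,1]$ and round.
\end{proof}

\begin{theorem}\label{T:lowdel}
Let $d\ge3$, and let $r=1$ if $d$ is odd and $r=2$ if $d$ is even. For
any $n$ and $\Delta$, there is a set of at most $n$ points in general
position in $\R^d$, with spread at most $\Delta$ and precision
$O(\log\Delta)$, whose Delaunay triangulation has complexity
\[
  \Omega\Bigl(\min\{n,\Delta^r\}
  \prod_{i=1}^{\ceil{d/2}-1}\min\{n,\Delta^{d+1-2i}\}\Bigr).
\]
For $n\ge\Delta^{d-1}$, this is $\Omega(\Delta^{\floor{d^2/4}+1})$.
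\end{theorem}

\begin{proof}
Let each $X_m$ be a sphere. For $m=2$ and $m=3$, we first construct an
$m$-layer with $N=\Theta(n_m)$ points and $\Omega(N^2)$ stable pairs.

For $m=2$, we use the trigonometric moment curve \cite{gale}. Take
$y=(\cos\phi,\sin\phi)$, $a=\sin2\phi$, and $w=\cos2\phi$, for $N$
evenly spaced angles $\phi\in[0,1/2]$. For any two of these angles
$\alpha$ and $\beta$, the function
$(1-\cos(\phi-\alpha))(1-\cos(\phi-\beta))$ is affine in $(y,a,w)$. Its
$w$-coefficient is $\frac12\cos(\alpha+\beta)\ge\frac14$, so every pair
is stable.

For $m=3$, we use the Veronese surface. Choose $N/2$ points $(u,v)$ in
each of the squares $[0,1]^2$ and $[3,4]\times[0,1]$. Choose them
$\Omega(1/\Delta)$ apart, on a grid of mesh $\Delta^{-O(1)}$, with no
three collinear. With $Q=1+u^2+v^2$, let
\[
  y=(2u,\,2v,\,u^2+v^2-1)/Q,\qquad a=uv/Q,\qquad w=v^2/Q.
\]
A line $v=\mu u+\nu$ through one point of each square has
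$|\mu|\le1/2$. The function $(v-\mu u-\nu)^2/Q$ is affine in $(y,a,w)$
with $w$-coefficient $1-\mu^2$, so those two points form a stable pair.

Lemma~\ref{L:stack} now gives an $(m+1)$-pattern with
$\Omega(n_mn_{m+1})$ stable sets. By induction, there is a $d$-pattern
with the claimed number of stable sets. Replace each of its points
$(y,w)$ by $p=(1+\e w)y$. Because $|y|=1$, the point
$(p,(|p|^2-1)/(2\e))$ is within $\e\Delta^{O(1)}$ of $(y,w)$. If $\e$
is a small enough power of $\Delta$, every stable set is therefore a
Delaunay simplex, and it remains one after sufficiently fine rounding.
\end{proof}

\subsection{Upper Bounds}

A \emph{configuration} in $\R^D$ is a convex body $K$ together with a
finite set $P\subset K$ whose points are at least unit distance apart.
Its diameter is the diameter of $K$. Let $K^*$ be the set of affine
functions that are nonnegative on $K$ and equal to $1$ at the centroid
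of $K$. Each of them is at most $D+1$ on $K$. For $\sigma\subseteq P$,
let $N(\sigma)$ be the convex set of functions in $K^*$ that vanish on
$\sigma$.

Adapting a term from \cite{bdg}, we call $\sigma$
\emph{$\delta$-protected} if some function $h_\sigma\in N(\sigma)$ is
at least $\delta$ on $P\setminus\sigma$. We fix one such function and
call it the \emph{witness} of $\sigma$. Any nonzero affine function
that maps $K$ into $[0,M]$, vanishes on $\sigma$, and is at least
$\delta$ on $P\setminus\sigma$ shows that $\sigma$ is
$(\delta/M)$-protected.

For a nonempty family $\F$ of $j$-element sets, let $\partial\F$ be the
family of their $(j-1)$-element subsets. The \emph{density} of $\F$ is
$|\F|/|\partial\F|$. Our goal is to bound the density of every family
of protected sets. For $j=1$ the density is $|\F|$, and a well-known
packing bound suffices; see for example \cite{anw}.

\begin{lemma}\label{L:pack}
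The boundary of a convex body of diameter at most $\Delta$ in $\R^D$
contains $O(\Delta^{D-1})$ points that are at least unit distance
apart.
\end{lemma}

\begin{proof}
At each point, place a ball of radius $1/4$ tangent to a supporting
hyperplane from the outside. These balls have disjoint interiors and
lie in a shell of thickness $1/2$ around the body. The shell has volume
$O(\Delta^{D-1})$.
\end{proof}

For $h\in K^*$ and a \emph{depth} $\eta>0$, define a norm on affine
functions by
\[
  \norm{f}_{h,\eta}=\max_{x\in K}\frac{|f(x)|}{h(x)+\eta}.
\]
This norm is continuous and nonincreasing in $\eta$, whereas
$\eta\norm f_{h,\eta}$ is nondecreasing. Inequalities between functions
are meant pointwise on $K$.

An \emph{$\eta$-cluster} is a subset of $K^*$ in which any two members
satisfy $h'+\eta\le2(h+\eta)$. For each depth $\eta$, we partition
$K^*$ into $\eta$-clusters called \emph{cells}, as follows. Take a
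maximal $\frac12\ln2$-separated set in the metric
\[
  d_\eta(h,h')=\max_K\Bigl|\ln\frac{h+\eta}{h'+\eta}\Bigr|,
\]
and assign each function to a nearest member of that set. On any ball
of constant radius around $h$, this metric is within a constant factor
of the norm $\norm\cdot_{h,\eta}$. By a packing argument, such a ball
meets $O(1)$ cells.

Vectors $f_i$ are \emph{$\theta$-independent} in a given norm if
$\norm{\sum\alpha_if_i}\ge\theta\sum|\alpha_i|$ for all real
$\alpha_i$. Let $c_0=10^{-4}$. A member $h$ of a convex set $N\subseteq
K^*$ is \emph{fat in $N$ at depth $\eta$} if there are $a_1,a_2\in N$
such that, in the norm $\norm\cdot_{h,\eta}$, the differences $a_1-h$
and $a_2-h$ have length at most $1$ and are $c_0$-independent.
Otherwise $h$ is \emph{thin}. The next two lemmas show that thin
functions cannot branch apart as the depth decreases.

\begin{lemma}\label{L:three}
Suppose each of $h_1,h_2,h_3\in K^*$ is thin in their convex hull $N$
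at every depth at least $\eta$. Then $h_j+\eta\le7(h_i+\eta)$ for some
$i\ne j$.
\end{lemma}

\begin{proof}
We begin with a claim about approximate midpoints. Let $h$ be one of
the three functions, let $f,f'\in N$, and let $e=f+f'-2h$.
\emph{If $\norm{f-h}_{h,\eta^*}\ge1/20$ and $\norm
e_{h,\eta^*}\le1/100$ at some depth $\eta^*>\eta$, then
$f\le3(h+\eta)$.}

Since $0\le f\le2h+e$, it suffices to show that $\norm e_{h,\eta}<1$.
If not, then $\norm e=1$ at some depth between $\eta$ and $\eta^*$, and
at that depth $\norm{f-h}\le2$. Apply thinness to the members $(f+h)/2$
and $(f+f')/2$ of $N$. We obtain $\alpha,\beta$ with
$|\alpha|+|\beta|=1$ and
\[
  \norm{\alpha(f-h)+\beta e}<2c_0.
\]
Hence $|\beta|<2|\alpha|+2c_0$, so $|\alpha|>0.3$. By monotonicity, the
displayed inequality also holds at depth $\eta^*$. There it gives
$0.3/20<1/100+2c_0$, which is false. This proves the claim.

Now suppose the lemma fails. Then all six numbers
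$\norm{h_j-h_i}_{h_i,\eta}$ exceed $6$. They tend to zero as the depth
grows, so their minimum is exactly $1/4$ at some depth $\eta^*>\eta$.
Write $\norm\cdot_i$ for $\norm\cdot_{h_i,\eta^*}$, and assume that
$\norm{h_2-h_1}_1=1/4$. Then
$\frac45\norm\cdot_1\le\norm\cdot_2\le\frac43\norm\cdot_1$.

Let $m$ be the point of the segment $h_1h_3$ with $\norm{m-h_1}_1=1/4$.
The vectors $h_2-h_1$ and $m-h_1$ have equal length and are not
$c_0$-independent. So either their sum or their difference has length
at most $4c_0$.

If the sum is short, apply the claim with $h=h_1$, $f=h_2$, and $f'=m$
to get $h_2\le3(h_1+\eta)$.

If the difference is short, then $\norm{h_3-m}_1\ge3/16-4c_0>1/8$. Thus
both $f=(m+h_1)/2$ and $f'=(3m-h_1)/2$ lie on the segment $h_1h_3$. We
have $\norm{f-h_2}_2\ge\frac45(\frac18-4c_0)$ and
$\norm{f+f'-2h_2}_2\le11c_0$. The claim with $h=h_2$ gives
$h_1\le2f\le6(h_2+\eta)$. Both cases contradict our assumption.
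\end{proof}

\begin{lemma}\label{L:needle}
Let $H$ be an $\eta_0$-cluster, and let $\eta\le\eta_0$. Suppose any
three members of $H$ are thin in their convex hull at every depth at
least $\eta$. Then $H$ meets $O(\log(2\eta_0/\eta))$ cells of depth
$\eta$.
\end{lemma}

\begin{proof}
Let $E(h)$ be the unit ball of $\norm\cdot_{h,\eta}$. At depth
$\eta_0$, the norms of all members of $H$ agree within a factor of $2$.
So the volumes of the balls $E(h)$ agree within a factor of
$(2\eta_0/\eta)^{D+1}$. Split $H$ into $O(\log(2\eta_0/\eta))$ classes
in which these volumes agree within a factor of $2$.

By Lemma~\ref{L:three}, any three members of a class include two with
$h'+\eta\le7(h+\eta)$, and therefore $E(h')\subseteq7E(h)$. If two
nested symmetric convex bodies have comparable volumes, then a constant
multiple of the smaller contains the larger. Since $h+\eta\in E(h)$, it
follows that $h+\eta=O(h'+\eta)$, so $d_\eta(h,h')=O(1)$. Each class is
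thus covered by two balls of constant radius.
\end{proof}

A cluster determines a single cap of $K$ on which all its members can
be compared. For a convex body $C$, write $\norm f_C=\max_C|f|$.
Independence \emph{on $C$} refers to this norm.

\begin{lemma}\label{L:cap}
Let $H$ be an $\eta$-cluster with $\eta=O(1)$, fix $h^*\in H$, and let
$C=\{x\in K:h^*(x)\le3\eta\}$. Every $h\in H$ is at most $7\eta$ on
$C$, and its zeros in $K$ lie in $C$.

Suppose also that $h$ and $a_1,a_2\in K^*$ have a common zero $p\in K$,
and that $a_1-h$ and $a_2-h$ are $\Omega(1)$-independent in
$\norm\cdot_{h,\eta}$. Then $h/\eta$, $a_1/\eta$, and $a_2/\eta$ are
$\Omega(1)$-independent on $C$.
\end{lemma}

\begin{proof}
The definition of a cluster gives $K\cap\{h\le\eta\}\subseteq
C\subseteq\{h\le7\eta\}$, which proves the first part.

Let $f=sh+\alpha_1(a_1-h)+\alpha_2(a_2-h)$. Evaluating at the centroid
of $K$ gives $|s|\le(1+\eta)\norm f_{h,\eta}$. Since $\norm
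h_{h,\eta}\le1$, independence then gives $|\alpha_1|+|\alpha_2|=O(\norm
f_{h,\eta})$.

It remains to show that $|f(x)|/(h(x)+\eta)\le\norm f_C/\eta$ for all
$x\in K$. This is immediate if $h(x)\le\eta$. Otherwise, the point
$p+(\eta/h(x))(x-p)$ lies in $C$, and the value of $f$ there is $\eta
f(x)/h(x)$.
\end{proof}

By John's theorem, any convex body $C\subset\R^D$ has an affine image
that contains the unit ball and lies in the concentric ball of radius
$D$. We then say that $C$ is \emph{round}. If $C$ is round and an
affine function $f$ has a zero in $C$, then $|\nabla f|\le\norm
f_C\le2D|\nabla f|$.

We can now prove the main reduction. Its last sentence is needed only
in Section~\ref{S:curved}.

\begin{lemma}\label{L:reduce}
Let $\F$ be a family of $2^{-B}$-protected $j$-element sets in a
configuration of diameter at most $\Delta$ in $\R^D$, where $j\ge2$,
$D\ge3$, and $B\ge1$. Let $\rho$ be its density. Either $\rho=O(B^2)$,
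or some configuration of diameter $O(\Delta)$ in $\R^{D-2}$ has a
family of $\Omega(2^{-B})$-protected $(j-1)$-element sets with density
$\Omega(\rho/B^2)$. If every point of the old configuration is
$\gamma$-protected, then every point of the new one is
$\Omega(\gamma)$-protected.
\end{lemma}

\begin{proof}
\emph{Finding a cap.}
Let $\delta=2^{-B}$, and let $\eta_1$ be the power of two in
$(\delta/4,\delta/2]$. For $\sigma\in\F$, let $\eta(\sigma)\ge\eta_1$
be the smallest power of two such that $h_\sigma$ is thin in
$N(\sigma\setminus\{p\})$, for every $p\in\sigma$ and at every depth at
least $\eta(\sigma)$. Nothing is fat at depths greater than
$(D+1)/c_0$. So $\eta(\sigma)$ takes $O(B)$ values, all at most
$\eta_0=2(D+1)/c_0$. Note that $K^*$ is an $\eta_0$-cluster.

Group the sets $\sigma$ by the depth $\eta(\sigma)$ and by the cell of
that depth containing $h_\sigma$. For each $\tau\in\partial\F$ and each
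depth $\eta$, Lemma~\ref{L:needle} applies to the witnesses of the sets
$\sigma\supset\tau$ with $\eta(\sigma)=\eta$. Thus $\tau$ appears in
$O(B^2)$ groups, and some group has density $\Omega(\rho/B^2)$. Fix
this group, and let $\eta$ be its depth.

If $p\in\sigma\setminus\sigma'$, then $h_\sigma(p)=0$ and
$h_{\sigma'}(p)\ge2\eta_1$. So a group of depth $\eta_1$ has only one
member, and in that case $\rho=O(B^2)$.

Otherwise, each $\sigma$ in the group has a point $p_\sigma$ such that
$h_\sigma$ is fat in $N(\sigma\setminus\{p_\sigma\})$ at some depth in
$[\eta/2,\eta)$. Apply Lemma~\ref{L:cap} to the cell, and divide
$h_\sigma$ and the two functions certifying its fatness by $15\eta$. We
obtain a cap $C$ containing every set in the group, and three functions
$a_0^\sigma,a_1^\sigma,a_2^\sigma$ for each $\sigma$. These functions
map $C$ into $[0,1]$, vanish on $\sigma\setminus\{p_\sigma\}$, and are
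$\Omega(1)$-independent on $C$. Moreover, $a_0^\sigma=\Omega(\delta)$
on $P\setminus\sigma$.

Apply an affine map that makes $C$ round. Since $C$ had diameter at
most $\Delta$, the points are now at least $1/\Delta$ apart.

\emph{Cleaning the family.}
Let $\e$ be a small constant. Split the group into $O(1)$ parts, in
each of which $\nabla a_i^\sigma$ varies by at most $\e$ for every $i$,
and keep the largest part. Color the points red or blue at random, and
keep $\sigma$ only if $p_\sigma$ is its unique red point. For some
coloring, the remaining family has density $\rho'=\Omega(\rho/B^2)$.

As long as some $(j-1)$-element set lies in at least one but fewer than
$\rho'$ members, delete those members. By the definition of density,
this process cannot delete everything. Let $\mathcal G$ be the
surviving family, and let
\[
  \F'=\{\sigma\setminus\{p_\sigma\}:\sigma\in\mathcal G\}.
\]
If we remove a blue point from a member of $\mathcal G$, at least
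$\rho'$ blue points can take its place. Hence $\F'$ has density at
least $\rho'/(j-1)$.

\emph{Projecting.}
Let $v_0,v_1,v_2$ be the three gradients of one member of $\mathcal G$.
They have bounded length and are $\Omega(1)$-independent. Let $W$ be
their span, and let $Z$ be the plane in $W$ orthogonal to
$v=v_0+v_1+v_2$. Let $\pi$ be the orthogonal projection onto $Z^\perp$.
The new configuration consists of $\pi(C)$ and the images of the points
used by $\F'$, all scaled by $2\Delta$.

Let $p\in\sigma$ and $p'\in\sigma'$ be blue points, where
$\sigma,\sigma'\in\mathcal G$. Our functions are nonnegative on $C$, so
\[
  \nabla a_i^\sigma\cdot(p'-p)\;\ge\;0\;\ge\;
  \nabla a_i^{\sigma'}\cdot(p'-p).
\]
It follows that $|v_i\cdot(p'-p)|\le\e|p'-p|$ for each $i$. The
component of $p'-p$ in $W$ thus has length $O(\e)|p'-p|$, and
$|\pi(p')-\pi(p)|\ge|p'-p|/2$. So we do have a configuration, and its
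diameter is $O(\Delta)$.

For $\sigma\in\mathcal G$, the component of $\nabla a_i^\sigma$ in $W$
is within $\e$ of $v_i$. We can therefore choose $\lambda_i\in[1/2,2]$
so that the gradient of $f_\sigma=\sum\lambda_ia_i^\sigma$ has
component exactly $v$ in $W$. Then $f_\sigma$ is constant along $Z$, so
it defines a function on $\pi(C)$, with values in $[0,6]$. It vanishes
on $\sigma\setminus\{p_\sigma\}$ and is $\Omega(\delta)$ at every other
blue point. Thus every member of $\F'$ is $\Omega(\delta)$-protected.

Finally, suppose a blue point $p\in\sigma$ is $\gamma$-protected, with
witness $g_p$. Choose $\mu_i=O(1)$ so that $g_p+\sum\mu_ia_i^\sigma$ is
constant along $W$. Add a constant multiple of $f_\sigma$ to make the
coefficient of every $a_i^\sigma$ nonnegative. The resulting function
is constant along $Z$, vanishes at $p$, and lies between $g_p$ and
$O(1)$ on $C$.
\end{proof}

Applying this lemma $j-1$ times, followed by Lemma~\ref{L:pack}, gives
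the density bound.

\begin{theorem}\label{T:density}
Let $1\le j\le(D+1)/2$ and $B\ge1$. In a configuration of diameter at
most $\Delta$ in $\R^D$, every family of $2^{-B}$-protected $j$-element
sets has density $O(B^{2j-2}\Delta^{D+1-2j})$.
\end{theorem}

When $D=2j-1$, the spread disappears from this bound. For faces of a
simplicial polytope, that case is known without the factor $B^{2j-2}$.
It is the Gr\"unbaum--Kalai--Sarkaria inequality, which follows from
the hard Lefschetz theorem \cite{kalai,adi}. Theorem~\ref{T:density}
says that each additional dimension costs one factor of $\Delta$.

\begin{theorem}\label{T:hull}
Let $P$ be a set of $n$ points in general position in $\R^d$, with
spread $\Delta$ and precision $b$. Its convex hull has complexity
$O(b^{O(1)}U_d(n,\Delta))$. Its Delaunay triangulation, weighted or
not, has complexity $O(b^{O(1)}U_{d+1}(n,\Delta))$.
\end{theorem}

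\begin{proof}
Let $K$ be the convex hull of $P$. Each facet of $K$ is the zero set in
$K$ of a determinant that takes integer values between $0$ and
$2^{O(b)}$ on $P$. Each proper face is the intersection of at most $d$
facets. The sum of their determinants shows that the face is
$2^{-O(b)}$-protected. Protection is affinely invariant, so we may
scale $P$ to have smallest distance $1$.

Let $F_j$ be the number of faces with $j$ vertices, where $F_0=1$.
Theorem~\ref{T:density} and the trivial bound $F_j\le nF_{j-1}$ give
\[
  F_j=O\bigl(b^{2j-2}\min\{n,\Delta^{d+1-2j}\}\bigr)\cdot F_{j-1}
  \qquad\text{for } 1\le j\le d/2.
\]
A simplicial $d$-polytope has $O(F_0+\dots+F_{\floor{d/2}})$ faces in
all \cite{mcmullen,seidel}. This proves the first claim.

For the second claim, lift the points to $\R^{d+1}$. The faces of the
lifted hull are $2^{-O(b)}$-protected. After we shrink the last
coordinate, the lifted set has spread $O(\Delta)$, and the same
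argument applies.
\end{proof}

By Theorem~\ref{T:lowhull}, the bounds for convex hulls and weighted
Delaunay triangulations are tight up to the factor $b^{O(1)}$, for all
$n$ and $\Delta$. Theorem~\ref{T:lowdel} gives the same conclusion for
unweighted points whose spread is not too small.

\begin{corollary}
Let $d\ge3$. Up to a factor polynomial in $\log\Delta$, the worst-case
complexity of the Delaunay triangulation of at most $n$ points in
general position in $\R^d$, with spread at most $\Delta$ and precision
$O(\log\Delta)$, is
\[
\begin{cases}
  n^{(d-1)/2}\min\{n,\Delta\}
    &\text{if $d$ is odd and $\Delta\ge n^{1/2}$,}\\
  n^{(d-2)/2}\min\{n,\Delta^2\}
    &\text{if $d$ is even and $\Delta\ge n^{1/3}$.}
\end{cases}
\]
\end{corollary}

\section{Points on a Paraboloid}
\label{S:curved}

For unweighted points of small spread, the exponents in
Theorems~\ref{T:lowdel} and~\ref{T:hull} still differ by about $d/2$.
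In this section, we reduce the difference to an absolute constant.

We use just one property of the paraboloid. If all distances in $P$ lie
between $1$ and $\Delta$, then every lifted point is
$\Delta^{-2}$-protected, because $|y-p|^2$ is an affine function of
$(y,|y|^2)$. Lemma~\ref{L:reduce} preserves this property up to a
constant factor. It therefore suffices to improve
Theorem~\ref{T:density} for graphs.

\subsection{Wide Normal Cones Are Rare}

The following lemma uses the device of adding a unit normal to a
boundary point, which goes back to Dudley \cite{dudley} and to
Bronshteyn and Ivanov \cite{bi}.

\begin{lemma}\label{L:wide}
Let $X$ be a finite subset of a convex body $C\subset\R^D$, and let
$0<\gamma,\theta\le1$. Suppose each $p\in X$ has affine functions
$g,a_0,\dots,a_s$ that map $C$ into $[0,1]$ and vanish at $p$, such
that $g\ge\gamma$ on $X\setminus\{p\}$ and $a_0,\dots,a_s$ are
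$\theta$-independent on $C$. Then
\[
  |X|=O\bigl(\theta^{-s}\gamma^{-(D-1-s)/2}\bigr).
\]
\end{lemma}

\begin{proof}
Make $C$ round. For each $p$, consider the functions
$f=g+\sum\lambda_ia_i$ with $1\le\lambda_i\le3$. Their gradients have
length between $\Omega(\theta)$ and $O(1)$, and they cover an
$(s+1)$-dimensional ball of radius $\Omega(\theta)$. That ball contains
a concentric $s$-dimensional ball orthogonal to the vector from the
origin to its center. So among the unit vectors $\nu=-\nabla f/|\nabla
f|$, we can choose $\Omega((\theta/\sqrt\gamma)^s)$ that are at least
$\sqrt\gamma$ apart.

Each $\nu$ is an outer normal of $C$ at $p$. Thus $p+\nu$ lies on the
boundary of the Minkowski sum of $C$ and the unit ball. If $\nu'$ was
chosen for another point $p'$, then both $\nu\cdot(p-p')$ and
$\nu'\cdot(p'-p)$ are $\Omega(\gamma)$, and hence
\[
  |(p+\nu)-(p'+\nu')|^2\ge4(p-p')\cdot(\nu-\nu')=\Omega(\gamma).
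\]
By Lemma~\ref{L:pack}, the total number of points $p+\nu$ is
$O(\gamma^{-(D-1)/2})$.
\end{proof}

\subsection{Curvature Saves a Dimension}

In dimension $k+3$, Theorem~\ref{T:density} bounds the density of a
graph by roughly $\Delta^k$. Here is why protected vertices do better.
In a very dense graph, many edges have nearly the same witness, so many
vertices have three nearly identical witnesses in common. Those
vertices lie in a small cap, and a small cap cannot hold many protected
points.

\begin{lemma}\label{L:graph}
Fix $k\ge72$ and $\e>0$. Suppose every point of a configuration in
$\R^{k+3}$ is $\Omega(\Delta^{-2})$-protected, and let $0<\delta\le1$.
Then every graph of $\delta$-protected pairs has density
$O(\delta^{-\e}\Delta^{k-1}\log^2\Delta)$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\e$. We may assume that the
graph has density at least $1$.

\emph{Finding a cap.}
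Consider all pairs $(G,\eta)$, where $\eta\le2(k+4)$ is a power of two,
and $G$ is a subgraph of density $\rho\ge1$ whose witnesses form an
$\eta$-cluster. The whole graph qualifies with the largest such $\eta$.
Every pair has $\eta>\delta/2$, since otherwise $G$ has just one edge.
Choose a pair that maximizes $\rho\eta^{-\e}$.

The original graph has density $O(\delta^{-\e}\rho)$, so it suffices to
prove that $\rho=O(\Delta^{k-1}\log^2\Delta)$. We may assume that
$\rho/\Delta^{k-1}$ exceeds any given constant. Let $V$ be the set of
endpoints of edges of $G$, so that $G$ has $\rho|V|$ edges.

Let $C$ be the cap from Lemma~\ref{L:cap}; it contains $V$. When we
work on $C$, we divide the edge witnesses by $7\eta$, so that they map
$C$ into $[0,1]$. Each $p\in V$ also has a function $g_p$ that maps $C$
into $[0,1]$, vanishes at $p$, and is $\Omega(\Delta^{-2})$ at every
other vertex.

\emph{Cleaning the graph.}
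Let $u_1$ be a small constant power of two, and partition the edges by
the cells of depth $u_1\eta$. By maximality, every subgraph of every
part has density at most $\max\{1,u_1^\e\rho\}=u_1^\e\rho$. By
repeatedly removing a vertex of minimum degree, we can direct the edges
so that each vertex has at most $2u_1^\e\rho$ incoming edges in each
part.

Let $u_0=\Theta(\Delta^{-1/4})$ be a power of two. Call a vertex
\emph{wide} if five of its edges have witnesses that are
$u_0$-independent on $C$. Lemma~\ref{L:wide} with $s=4$ shows that the
number of wide vertices is $O(u_0^{-4}\Delta^{k-2})=O(\Delta^{k-1})$,
which is at most $\rho/4$. Delete them, losing at most $\rho|V|/4$
edges.

The witnesses at any remaining vertex lie within distance $O(u_0)$ of a
linear subspace of dimension at most four. To see this, choose five of
them greedily, each as far as possible from the span of its
predecessors. If the fifth distance is $t$, these five are
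$\Omega(t)$-independent, so $t=O(u_0)$.

A \emph{scale} is a power of two in $[u_0,4]$. There are
$T=O(\log\Delta)$ scales. For each scale $u$, partition the space of
affine functions into a grid of \emph{$u$-boxes} of diameter at most
$u$ in $\norm\cdot_C$, using cubes in coordinates that make $C$ round.
The witnesses at any one vertex meet at most $N_u=O(u^{-4})$ of these
boxes. Now repeat the following deletions until neither applies.
\begin{itemize}
\item If a vertex has fewer than $\rho/4$ incoming edges, delete them.
\item If a vertex has fewer than $\rho/(4TN_u)$ outgoing edges with
witnesses in some $u$-box, delete those edges.
\end{itemize}
Each rule removes at most $\rho|V|/4$ edges in total, so some edges
survive. Let $X$ be the set of their heads.

Any $u$-box containing a surviving witness is used by at least
$\rho/(4TN_u)$ distinct heads, and each head uses at most $N_u$ boxes.
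So the number of $u$-boxes in use is
\begin{equation}\label{E:boxes}
  O\bigl(T|X|u^{-8}/\rho\bigr).
\end{equation}

The incoming witnesses of any $p\in X$ meet at least $u_1^{-\e}/8$
cells of depth $u_1\eta$. If $u_1$ is small enough, this exceeds the
bound $O(\log(2/u_1))$ of Lemma~\ref{L:needle}. So $p$ has three
incoming witnesses $h_1^p,h_2^p,h_3^p$, one of which is fat in their
convex hull at some depth at least $u_1\eta$. Passing to depth $\eta$
multiplies norms by at least $u_1$. By Lemma~\ref{L:cap}, three convex
combinations of these witnesses are $\Omega(1)$-independent on $C$.
Since the witnesses are bounded on $C$, they are themselves
$\theta$-independent on $C$, for some constant $\theta\in(0,1]$.

\emph{A small cap at each vertex.}
For $p\in X$, define
\[
  C_p(u)=\{x\in C:(h_1^p+h_2^p+h_3^p)(x)\le u\},
  \qquad M_p(u)=\norm{g_p}_{C_p(u)}/u.
\]
We have $M_p(4)\le1/4$ and $M_p(u/2)\le2M_p(u)$. Assign to $p$ the
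largest scale $u$ with $M_p(u)\ge4/\theta$, or the scale $u_0$ if there
is none. At the assigned scale $u$, the number $M=M_p(u)$ is at most
$8/\theta$.

The cap $C_p(u)$ contains $p+(u/4)(C-p)$. Thus every affine function
$f$ vanishing at $p$ satisfies $\norm f_{C_p(u)}\ge(u/4)\norm f_C$. In
particular, the three functions $h_i^p/u$ are $(\theta/4)$-independent
on $C_p(u)$.

If $u>u_0$, then $M\ge4/\theta$, and we gain a fourth function. Let
$f=\sum\alpha_ih_i^p+\beta g_p/M$ and $\alpha=\sum|\alpha_i|$. Then
\begin{equation}\label{E:four}
  \frac{\norm f_{C_p(u)}}{u}\;\ge\;
  \max\Bigl\{|\beta|-\alpha,\;\frac{\theta\alpha-|\beta|/M}{4}\Bigr\}
  \;\ge\;\frac{\theta}{24}(\alpha+|\beta|).
\end{equation}
For the last inequality, use the first term when $|\beta|\ge2\alpha$
and the second term otherwise.

\emph{Counting.}
Fix a scale $u$ that is assigned to at least $|X|/T$ vertices. By
\eqref{E:boxes} and the pigeonhole principle, these vertices include a
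set $Q$ whose triples $(h_1^p,h_2^p,h_3^p)$ all lie in the same triple
of $u$-boxes, with
\begin{equation}\label{E:Q}
  |Q|=\Omega\Bigl(\frac{\rho^3u^{24}}{T^4|X|^2}\Bigr).
\end{equation}
Fix $q\in Q$, and let $C'=C_q(4u)$. For every $p\in Q$ we have
$C_p(u)\subseteq C'\subseteq C_p(7u)$. Shrinking $C_p(7u)$ toward $p$
by a factor of $7$ maps it into $C_p(u)$. So $g_p$ and each $h_i^p$ are
$O(u)$ on $C'$. After dividing these functions by $\Theta(u)$, we can
apply Lemma~\ref{L:wide} to $Q\subset C'$ with
$\gamma=\Omega(1/(u\Delta^2))$.

Suppose first that $u>u_0$. By \eqref{E:four}, we may take $s=3$, which
gives $|Q|=O((u\Delta^2)^{(k-1)/2})$. Also by \eqref{E:four}, every
vertex with scale $u$ has four functions that are
$\Omega(u)$-independent on $C$ itself. A second application of
Lemma~\ref{L:wide} gives $|X|=O(Tu^{-3}\Delta^{k-1})$. Substituting
both bounds into \eqref{E:Q}, we find
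\[
  \rho^3=O\bigl(T^6u^{(k-1)/2-30}\Delta^{3k-3}\bigr)
        =O\bigl(T^6\Delta^{3k-3}\bigr).
\]

If $u=u_0$, we take $s=2$ in both applications. We obtain
$|Q|=O((u_0\Delta^2)^{k/2})$ and $|X|=O(\Delta^k)$. Since $k\ge72$ and
$u_0=\Theta(\Delta^{-1/4})$, it follows that
\[
  \rho^3=O\bigl(T^4u_0^{k/2-24}\Delta^{3k}\bigr)
        =O\bigl(T^4\Delta^{3k-3}\bigr).
\]
In both cases, $\rho=O(\Delta^{k-1}\log^2\Delta)$.
\end{proof}

\begin{theorem}\label{T:del}
The Delaunay triangulation of any $n$ points in general position in
$\R^d$, with spread $\Delta$ and precision $O(\log\Delta)$, has
complexity
\[
  O\bigl(\Delta^{38}\,U_d(n,\Delta)\bigr)
  =O\bigl(\Delta^{\floor{d^2/4}+38}\bigr).
\]
\end{theorem}

\begin{proof}
Lift the points as in Theorem~\ref{T:hull}. We obtain a configuration
of diameter $O(\Delta)$ in $\R^{d+1}$ whose points are
$\Delta^{-2}$-protected and whose faces are $\Delta^{-O(1)}$-protected.
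Again let $F_j$ count the faces with $j$ vertices. Fix $\e>0$, and for
$1\le j\le\ceil{d/2}$ write $k=d+2-2j$.

Theorem~\ref{T:density} always gives $F_j/F_{j-1}=O(\Delta^{k+\e})$. If
$j\ge2$ and $k\ge72$, we instead apply Lemma~\ref{L:reduce} exactly
$j-2$ times. Unless the density is already polylogarithmic, this
produces a graph in a configuration in $\R^{k+3}$ whose points are
$\Omega(\Delta^{-2})$-protected. Lemma~\ref{L:graph}, with a suitably
smaller value of $\e$, then gives $F_j/F_{j-1}=O(\Delta^{k-1+\e})$.

Thus $F_j/F_{j-1}=O(\Delta^\e\min\{n,\Delta^{d+1-2j}\})$ for all but at
most $37$ values of $j$. Each exception costs one more factor of
$\Delta$. Multiplying these bounds with $\e=1/d$ proves the theorem.
\end{proof}

\section{Conclusions}

We have determined the worst-case complexity of convex hulls and
weighted Delaunay triangulations as a function of size and spread in
every dimension, up to a factor polynomial in the precision. For
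unweighted Delaunay triangulations with logarithmic precision, the
worst-case exponent of $\Delta$ lies between $\floor{d^2/4}+1$ and
$\floor{d^2/4}+38$ for every $d\ge3$.

Our upper bounds do not cover arbitrary real coordinates. We use
integrality only to show that faces are protected, so the bounds do
hold for real points whose faces are all $2^{-O(b)}$-protected. In
Theorem~\ref{T:hull}, the factor $b^{O(1)}$ comes from two uses of the
pigeonhole principle, one on depths and one on volumes. Can it be
removed? A version of Theorem~\ref{T:density} without this factor would
imply the Gr\"unbaum--Kalai--Sarkaria inequality for polytopes up to a
constant, so algebraic tools may be needed.

We have also not found the exact Delaunay exponent, and we made no
attempt to optimize the constant $38$. We conjecture that
Theorem~\ref{T:lowdel} is tight. The main step would be to prove
Lemma~\ref{L:graph} for every $k\ge3$. The constructions in $\R^3$ and
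$\R^4$ show that it fails for $k=1$ and $k=2$.

\end{document}
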